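\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\def \Z {{\mathbb Z}}
\def \cF {{\mathcal F}}
\def \cG {{\mathcal G}}
\def \cN {{\mathcal N}}
\def \con {\longleftrightarrow}
\def \ncon {\mathrel{\kern 4pt\not\kern-4pt\longleftrightarrow}}

\begin{document}
\title{Connecting two boxes\\ in critical Bernoulli percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study critical bond percolation on $\Z^d$, with the case $d=3$ in mind.
We prove an estimate of Russo--Seymour--Welsh type which needs no hypothesis:
along an infinite sequence of scales $n$, any two boxes of size $n$ at distance
$O(n)$ are connected with probability at least a negative power of $\ln n$.
If the clusters have a volume exponent and a fractal dimension, then long boxes
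are crossed in the hard direction with probability $n^{-o(1)}$, at every scale.
Both results come from a new connection inequality, valid on every finite graph.
\end{abstract}

\section{Introduction}
We work with bond percolation on $\Z^d$: the edges are independently open with
probability $p$. We write $\Lambda(n)=[-n,n]^d\cap\Z^d$, and $C(x)$ for the open
cluster of~$x$. Cerf \cite{CT} proved, for site percolation on $\Z^3$, that if
$\theta(p)>0$, then any two points of $\Lambda(n)$ can be joined through
$O((\ln n)^2)$ closed sites. This was meant as a step towards $\theta(p_c)=0$.
Kozma and Nitzan \cite{KN} reduced the latter problem to the inequality
\begin{equation}\label{kn}
P(o\con T)\,\geq\,P(o\con U)\,\min_{z\in U}P(z\con T)\,,
\end{equation}
and it was solved in 2026 \cite{LE,OA}; see \cite{BR,GO,JLS} for proofs
of~\eqref{kn}.

The problem of joining two prescribed places by an open path remains at $p_c$
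itself. In the plane it is settled by the theory of Russo, Seymour and Welsh
\cite{RU,SW}, which has been extended to slabs \cite{BS,NTW}. In three dimensions,
a flat box is crossed in the easy direction with positive probability \cite{KE},
but this gives no control on where the path goes. For two prescribed boxes, or for
a crossing in the hard direction, the lower bounds known to us are negative powers
of $n$ \cite{CA,BD}. Our main result replaces the power by a logarithm.

\begin{theorem}\label{main}
Let $d\geq 2$ and $p=p_c$. There is an infinite set $\cN$ of integers $n\geq 3$ with
the following property. For every $k\geq 1$, there exists $\gamma=\gamma(d,k)$
such that
$$\forall n\in\cN\quad\forall x,y\in\Lambda(kn)\qquad
P\big(x+\Lambda(2n)\con y+\Lambda(2n)\big)\,\geq\,\frac{1}{(\ln n)^\gamma}\,.$$
\end{theorem}
\noindent
In terms of travel times, the two boxes are at travel time zero with this
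probability, however small they are compared to their distance and whatever the
direction of $y-x$. To confine the path to a tube, we need to know that a large
cluster has a single length scale. We say that (S) holds if there exist
$\delta\geq 2$, $D>0$ and an integer $a\geq 2$ such that:
\smallskip

\noindent
$\bullet\quad$ $P(|C(0)|\geq v)\leq v^{-1/\delta+o(1)}$.
\smallskip

\noindent
$\bullet\quad$ With probability at least $n^{-D/\delta-o(1)}$, we have
$|C(0)|\leq n^{D+o(1)}$, and at least $n^{D-o(1)}$ sites of
$\Lambda(2n)\setminus\Lambda(n)$ are joined to $0$ in $\Lambda(an)$.
\smallskip

\noindent
Here $\delta$ is the volume exponent and $D$ the fractal dimension. Unlike the
hyperscaling postulates of \cite{BCKS}, this hypothesis does not bound the number
of large clusters, and it is expected to hold in every dimension.

\begin{theorem}\label{tube}
Let $d\geq 2$, $p=p_c$, and suppose that (S) holds. For every $k\geq 1$, the box
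$[0,kn]\times[0,n]^{d-1}$ is crossed in the first direction with probability
$n^{-o(1)}$ as $n\to\infty$.
\end{theorem}
\noindent
These results fall short of the full box crossing conjecture in three respects.
The bounds are not constants, theorem~\ref{main} holds along a subsequence, and the
confinement is conditional. Both follow from the unconditional finite size
estimate of proposition~\ref{chain}, whose main ingredient is the next inequality.

\begin{theorem}\label{ineq}
Consider bond percolation with parameter $p\in(0,1)$ on a graph with $N$ vertices.
Let $o$ be a vertex, let $T,U$ be sets of vertices, and let $\varphi>0$ be such that
$P(z\con T)\geq\varphi$ for all $z\in U$. Set $J=1+\lfloor\log_2N\rfloor$ and
$$\chi=\sum_{z\in U}P(o\con z)\,,\qquad
R=\max_{z\in U}\,\max_{v\geq 1}\,\sqrt v\,P(|C(z)|\geq v)\,.$$
If $\chi>0$, then
$$P(o\con T)\,\geq\,\Big(\frac{1-p}{16}\Big)^4
\min\Big(\,\frac{\chi^2}{E(|C(o)\cap U|^2)}\,,\ \frac{\chi\,\varphi^2}{J^6R^2}\,\Big)\,.$$
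\end{theorem}
\noindent
Let us compare it with~\eqref{kn}. Suppose that, at $p_c$, a cluster of diameter $n$
has probability $\pi$ and volume $V$. Let $U$ be a box of size $n$ at distance $n$
from $o$, and let $\varphi\approx\pi$. Then~\eqref{kn} gives $\pi^2$, so a power of $n$
is lost at each use. On the other hand $\chi\approx V\pi$ and $R^2\approx V\pi^2$, so both
terms of the minimum are of order $\pi$, up to logarithms. The conclusion has the
same order as the hypothesis, and the inequality can be iterated.

The proof computes a covariance along the exploration of a cluster, and bounds it
with the three point inequality of Gladkov \cite{GL} and two variance estimates. The
use of exploration martingales is in the spirit of \cite{AKN,HL}. The green sites and
the decomposition at a pivotal edge in lemma~\ref{small} are adapted from
\cite{AB}. The steering by lattice symmetries goes back to \cite{GM}, and is also
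used in \cite{CT,KN}.

\section{Basic notation}
We write $q=1-p$. Given a graph and a target $T$, we set
$$\tau(x,y)=P(x\con y)\,,\qquad f(x)=P(x\con T)\,.$$
If $O$ is a set of vertices, we denote by $P^O,\tau_O,f_O$ the same objects for
percolation on the graph deprived of $O$. By convention, a vertex of $O$ is connected
to nothing. We use the Harris and BK inequalities \cite{GR}, and the three following
results.
\smallskip

\noindent
$\bullet\quad$ (Gladkov \cite{GL}) For bond percolation with arbitrary edge parameters,
and any vertices $a,b,c$,
\begin{equation}\label{glad}
P(a\con b\con c)^2\,\leq\,8\,\tau(a,b)\,\tau(b,c)\,\tau(a,c)\,.
\end{equation}

\noindent
$\bullet\quad$ (Hutchcroft \cite{HP}, theorem 2.2) For a finite non-empty set $\Lambda$, let
$K_\Lambda=\max_x|C(x)\cap\Lambda|$ and let $\mu$ be the least integer such that
$P(K_\Lambda\geq\mu)\leq 1/e$. Then
\begin{equation}\label{tight}
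\forall s\geq 1\qquad P(K_\Lambda\geq s\mu)\,\leq\,e^{-s/9}\,.
\end{equation}

\noindent
$\bullet\quad$ (Aizenman and Barsky \cite{AB}) On $\Z^d$ at $p_c$, there is $c>0$ such that
\begin{equation}\label{ab}
\forall h\in(0,1)\qquad 1-E\big((1-h)^{|C(0)|}\big)\,\geq\,c\sqrt h\,.
\end{equation}

In sections 3 and 4 we are in the setting of theorem~\ref{ineq}. We add to the graph
a vertex $s$ and an edge from $s$ to $o$, open with probability $p$. The symbols
$\tau,f,C$ still refer to the original graph. We explore the cluster $K$ of $s$ as
follows. We start from $K_0=\{s\}$. At step $t\geq 1$ we choose, by a fixed rule, an
unrevealed edge $e_t=(u_t,a_t)$ with $u_t\in K_{t-1}$ and $a_t\notin K_{t-1}$, and we
reveal it. The set $K_t$ is $K_{t-1}\cup\{a_t\}$ if $e_t$ is open, and $K_{t-1}$ otherwise.
We stop when there is no such edge. Let $\cF_t$ be the information available after
step $t$. Given $\cF_t$, the unrevealed edges are independent with parameter $p$.

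For a function $X$ of the configuration $\omega$, let $\partial_tX$ be the conditional
expectation, given $\cF_{t-1}$, of the increment of $X$ when $e_t$ is switched from
closed to open. We set $\partial_tX=0$ once the exploration has stopped. We have
$$E(X\mid\cF_t)-E(X\mid\cF_{t-1})\,=\,(\omega(e_t)-p)\,\partial_tX\,.$$
By orthogonality of martingale increments,
\begin{equation}\label{var}
pq\sum_tE\big((\partial_tX)^2\big)\,\leq\,E(X^2)\,,
\end{equation}
and, whenever $X$ is a function of the set $K$,
\begin{equation}\label{cov}
\text{Cov}(X,Y)\,=\,pq\sum_tE\big(\partial_tX\,\partial_tY\big)\,.
\end{equation}
Close $e_t$ and consider the cluster of $a_t$. We let $D_t$ be this cluster if it does
not contain $s$, and $D_t=\varnothing$ otherwise. We call $D_t$ the pendant cluster. It
does not depend on the state of $e_t$, and it consists of the vertices $z$ such that
$e_t$ is pivotal for $\{z\in K\}$. We set
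$$\Delta_t(z)\,=\,\partial_t1_{\{z\in K\}}\,=\,P(z\in D_t\mid\cF_{t-1})\,,\qquad
\delta_t\,=\,\partial_t1_{\{s\leftrightarrow T\}}\,.$$
Since $P(s\con T)=pf(o)$, inequality~\eqref{var} gives
\begin{equation}\label{delta}
\sum_tE(\delta_t^2)\,\leq\,f(o)/q\,.
\end{equation}

\section{An application of the three point inequality}
A vertex cannot belong to $K$ and be connected to $T$ unless $s$ is connected to $T$.
We turn this remark into a bound on $\tau(o,z)$.

\begin{lemma}\label{three}
For every $z\in U$,
$$\tau(o,z)\,\leq\,\sqrt8\,\sum_tE\Big(\sqrt{\delta_t/\varphi}\ \Delta_t(z)^{3/2}
+\delta_t\,\Delta_t(z)\Big)\,.$$
\end{lemma}
\begin{proof}
We first note that, on any finite graph and for any vertices $a,z$,
\begin{equation}\label{set}
P(a\con T,\,z\con T)\,\leq\,\sqrt8\,\Big(\sqrt{\tau(a,z)f(a)f(z)}+f(a)f(z)\Big)\,.
\end{equation}
This is trivial if $a$ or $z$ is in $T$. Otherwise, contract $T$ to one vertex and
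apply~\eqref{glad}. By the BK inequality, $a$ and $z$ are connected in the contracted
graph with probability at most $\tau(a,z)+f(a)f(z)$, and~\eqref{set} follows.

The events $\{z\in K\}$ and $Y=\{z\con T,\ s\ncon T\}$ are disjoint. The first has
probability $p\,\tau(o,z)$ and the second has probability at least $qf(z)$. Hence,
by~\eqref{cov},
\begin{equation}\label{dis}
\tau(o,z)f(z)\,\leq\,\sum_tE\big(\Delta_t(z)\,\Gamma_t\big)\,,\qquad\text{where}\quad
\Gamma_t=-\partial_t1_Y\,.
\end{equation}
Opening $e_t$ cannot create $Y$, because a path from $z$ to $T$ through $e_t$ would
connect $s$ to $T$. It destroys $Y$ exactly when, with $e_t$ closed, both $z$ and $a_t$
are connected to $T$ and $s$ is not. Let $O$ be the cluster of $s$ when $e_t$ is closed.
Every revealed edge has an endpoint in $O$, so, given $\cF_{t-1}$ and $O$, the
configuration outside $O$ has law $P^O$. Therefore
$$\Gamma_t=E\big(1_{\{O\cap T=\varnothing\}}P^O(a_t\con T,\,z\con T)\mid\cF_{t-1}\big)\,,$$
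$$\delta_t=E\big(1_{\{O\cap T=\varnothing\}}f_O(a_t)\mid\cF_{t-1}\big)\,,\qquad
\Delta_t(z)=E\big(\tau_O(a_t,z)\mid\cF_{t-1}\big)\,.$$
We apply~\eqref{set} to $P^O$, we bound $f_O(z)$ by $f(z)$, and we use the
Cauchy--Schwarz inequality to average over $O$. This gives
$$\Gamma_t\,\leq\,\sqrt8\,\Big(\sqrt{\Delta_t(z)\,\delta_t\,f(z)}+\delta_t\,f(z)\Big)\,.$$
We insert this in~\eqref{dis} and we divide by $f(z)\geq\varphi$.
\end{proof}

\section{The pendant clusters}
We now classify the pendant clusters by their size. For an integer $v\geq 1$, we set
$$\Delta^v_t(z)\,=\,P\big(z\in D_t,\ v\leq|D_t|<2v\mid\cF_{t-1}\big)\,.$$
The first estimate uses the lower bound on $|D_t|$, and the second the upper bound.

\begin{lemma}\label{large}
For every $z\in U$ and $v\geq 1$,
$$\sum_tE\big(\Delta^v_t(z)^2\big)\,\leq\,\frac2q\,P(|C(z)|\geq v)\,\tau(o,z)\,.$$
\end{lemma}
\begin{proof}
Let $M=P(|C(z)|\geq v)$. For $t\geq 1$, let $C^t(z)$ be the cluster of $z$ once all the
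edges revealed up to step $t$ have been closed, and let
$$B_t=\{z\in K,\ |C^t(z)|\geq v\}\,,\qquad
N_t=P(B_t\mid\cF_t)\,,\qquad N_t^-=P(B_t\mid\cF_{t-1})\,.$$
We put $N_0=N_1^-$, so that $N_0\leq p\,\tau(o,z)$. The cluster $C^t(z)$ uses only
unrevealed edges of the original graph, hence all these numbers lie in $[0,M]$. The
events $B_t$ decrease, hence $N_t^-\leq N_{t-1}$.

The cluster $C^t(z)$ does not depend on the state of $e_t$. If $z\in D_t$, then
$C^t(z)=D_t$, because the revealed open edges are attached to $s$. Thus
$$N_t-N_t^-=(\omega(e_t)-p)\,g_t\,,\qquad
g_t=P\big(z\in D_t,\ |D_t|\geq v\mid\cF_{t-1}\big)\geq\Delta^v_t(z)\,.$$
The function $\psi(x)=x(2M-x)$ is non-negative and increasing on $[0,M]$, and
$$E\big(\psi(N_t)\mid\cF_{t-1}\big)\,=\,\psi(N_t^-)-pq\,g_t^2\,\leq\,\psi(N_{t-1})-pq\,g_t^2\,.$$
Summing over $t$, we get $pq\sum_tE(g_t^2)\leq\psi(N_0)\leq 2Mp\,\tau(o,z)$.
\end{proof}

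\begin{lemma}\label{small}
For every $v\geq 1$,
$$\sum_tE\Big(\Big(\sum_{z\in U}\Delta^v_t(z)\Big)^2\Big)\,\leq\,\frac{16}{q}\,v\,\chi\,.$$
\end{lemma}
\begin{proof}
We colour each original vertex green with probability $h=1/(4v)$, independently of
everything else. Let $W$ consist of $s$ and the green vertices. For an oriented edge
$b=(x,y)$, let $\omega_b$ be the configuration with $b$ closed, and let $O_b$ be the set of
vertices connected to $W$ in $\omega_b$. We call $b$ a root if:
\smallskip

\noindent
$\bullet\quad$ $y\notin O_b$, and $x$ is connected to $s$ in $\omega_b$.
\smallskip

\noindent
$\bullet\quad$ $x$ stays connected to $W$ in $\omega_b$ when any one further edge is closed.
\smallskip

\noindent
Let $\cG_b$ be generated by $W$, by $O_b$ and by the states of the edges other than $b$
which touch $O_b$. Whether $b$ is a root is determined by $\cG_b$. Given $\cG_b$, the
edge $b$ and the edges not touching $O_b$ are independent with parameter $p$.

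We say that a root $b$ screens a vertex $z\in K$ if $z\notin O_b$. In this case $b$ lies
on every open path from $s$ to $z$. By definition, the tail of a root is never
screened. Moreover a vertex $z$ is screened by at most one root. Indeed, of two such
roots on an open path from $s$ to $z$, the first would screen the tail of the second.

Let $L_b$ be the cluster of $y$ in $\omega_b$, and let
$$X_b\,=\,|L_b\cap U|\ 1_{\{b\text{ is an open root}\}}\,.$$
We first bound $\sum_bE(X_b^2)$. If $b$ is an open root and $z\in L_b$, then $z\in K$, the
edge $b$ screens $z$, and $L_b$ has no green vertex. Fix $\omega$ and $z\in K$. The edges
pivotal for $\{z\in K\}$ cut off a nested family of sets containing $z$, and $L_b$ is one of
them. The probability that some member of this family has at least $m$ vertices and
no green vertex is at most $(1-h)^m$. Summing over $m\geq 1$, and recalling that at most
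one root screens $z$, we get
\begin{equation}\label{xb}
\sum_bE(X_b^2)\,\leq\,\sum_{z\in U}E\Big(\sum_b|L_b|\,1_{\{b\text{ open root},\ z\in L_b\}}\Big)
\,\leq\,\frac{p\,\chi}{h}\,.
\end{equation}

We next run the exploration conditionally on $\cG_b$. If $e_t$ is the edge $b$ or does
not touch $O_b$, let $I^b_t$ be the conditional expectation, given $\cG_b$ and $\cF_{t-1}$,
of the increment of $X_b$ when $e_t$ is opened. Otherwise let $I^b_t=0$. As
in~\eqref{var},
\begin{equation}\label{ib}
pq\sum_tE\big((I^b_t)^2\big)\,\leq\,E(X_b^2)\,.
\end{equation}
Let $A^b_t$ be the event that $b$ is a root and that either $b=(u_t,a_t)$, or
$u_t,a_t\notin O_b$. It is determined by $\cG_b$ and $\cF_{t-1}$. In the first case $u_t$ is
the tail of $b$, and in the second case $b$ screens $u_t$. Hence, for fixed $t$, the events
$A^b_t$ are pairwise disjoint. On $A^b_t$, the state of $e_t$ does not affect $O_b$, and
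opening $e_t$ cannot decrease $X_b$.

Suppose that $D_t$ is non-empty and has no green vertex. Open $e_t$, and consider the
path from $s$ to $a_t$ formed by revealed open edges and by $e_t$. Closing $e_t$
disconnects $a_t$ from $W$. Let $b=(x,y)$ be the first edge of the path with this
property. Then $b$ is a root. Indeed, if closing $b$ and another edge $b'$ disconnected
$x$ from $W$, then closing $b'$ alone would do so, and $b'$ would be an earlier edge of the
path disconnecting $a_t$ from $W$. So $A^b_t$ occurs, whatever the state of $e_t$, and
opening $e_t$ increases $X_b$ by $|D_t\cap U|$.

A set of fewer than $2v$ vertices has no green vertex with probability at least $1/2$.
It follows that
$$\frac12\sum_{z\in U}\Delta^v_t(z)\,\leq\,
E\Big(\sum_b1_{A^b_t}\,I^b_t\ \Big|\ \cF_{t-1}\Big)\,.$$
The sum on the right has at most one non-zero term. By Jensen's inequality,
$$\Big(\sum_{z\in U}\Delta^v_t(z)\Big)^2\,\leq\,4\sum_bE\big((I^b_t)^2\mid\cF_{t-1}\big)\,.$$
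We take expectations, we sum over $t$, and we conclude with~\eqref{ib} and~\eqref{xb}.
\end{proof}

\begin{proof}[Proof of theorem~\ref{ineq}]
We sum lemma~\ref{three} over $z\in U$. We obtain
$\chi\leq\sqrt8\,(\varphi^{-1/2}S_1+S_2)$, where
$$S_1=\sum_tE\Big(\sqrt{\delta_t}\sum_{z\in U}\Delta_t(z)^{3/2}\Big)\,,\qquad
S_2=\sum_tE\Big(\delta_t\sum_{z\in U}\Delta_t(z)\Big)\,.$$
We have $\sum_{z\in U}\Delta_t(z)=\partial_t|K\cap U|$. By the Cauchy--Schwarz
inequality, \eqref{var} and~\eqref{delta},
$$S_2\,\leq\,q^{-1}\sqrt{f(o)\,E(|C(o)\cap U|^2)}\,.$$
To bound $S_1$, we write $\Delta_t(z)=\sum_v\Delta^v_t(z)$, where $v$ runs over the $J$
values $1,2,\dots,2^{J-1}$. By convexity and by the Cauchy--Schwarz inequality,
$$\sum_{z\in U}\Delta_t(z)^{3/2}\,\leq\,\sqrt J\,\sum_v
\Big(\sum_{z\in U}\Delta^v_t(z)\Big)^{1/2}\Big(\sum_{z\in U}\Delta^v_t(z)^2\Big)^{1/2}\,.$$
We apply H\"older's inequality to $\sum_tE$, with exponents $4,4,2$. Using~\eqref{delta}
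and lemmas~\ref{small} and~\ref{large}, we get
$$S_1\,\leq\,\sqrt J\,\sum_v\Big(\frac{f(o)}{q}\Big)^{1/4}\Big(\frac{16\,v\chi}{q}\Big)^{1/4}
\Big(\frac{2R\chi}{q\sqrt v}\Big)^{1/2}
\,=\,\frac{\sqrt8}{q}\,J^{3/2}f(o)^{1/4}\chi^{3/4}R^{1/2}\,.$$
One of $\sqrt8\,\varphi^{-1/2}S_1$ and $\sqrt8\,S_2$ is at least $\chi/2$. In the first case
$f(o)\geq(q/16)^4\chi\varphi^2/(J^6R^2)$. In the second case
$f(o)\geq q^2\chi^2/(32\,E(|C(o)\cap U|^2))$.
\end{proof}

\section{Chains of boxes}
We return to $\Z^d$, with any $p\in(0,1)$. For an integer $V\geq 1$, we set
$$\rho(V)\,=\,\max_{1\leq v\leq V}\sqrt{v/V}\ P(|C(0)|\geq v)\,.$$
We have $V^{-1/2}\leq\rho(V)\leq 1$, and
\begin{equation}\label{rho}
\forall V'\geq V\quad\forall v\leq V'\qquad P(|C(0)|\geq v)\,\leq\,\rho(V)\sqrt{V'/v}\,.
\end{equation}
In particular $\rho$ is non-increasing. For $n,m\geq 1$, we define
$$\kappa(n,m,V)\,=\,\frac{1}{V\rho(V)}\sum_{z\in\Lambda(2n)\setminus\Lambda(n)}
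P\big(0\con z\text{ in }\Lambda(m),\ |C(0)|\leq V\big)\,.$$
By~\eqref{rho}, the sum is at most $2V\rho(V)$, so $\kappa\leq 2$. When $\kappa$ is not small, the
clusters of volume $V$ spread to distance $n$. We first check that such clusters are
then not rare in a box of size $n$.

\begin{lemma}\label{dense}
There is $c>0$ such that, if $V\geq 4$ and $\kappa=\kappa(n,m,V)\geq 1/V$, then
$$|\Lambda(2n)|\,\rho(V)\,\geq\,c\,V\kappa^3(\ln V)^{-3/2}\,.$$
\end{lemma}
\begin{proof}
Write $\Lambda=\Lambda(2n)$, $\rho=\rho(V)$, $Y=|C(0)\cap\Lambda|$ and $r=\kappa^2V/16$. We have
$E(Y1_{\{|C(0)|\leq V\}})\geq\kappa\rho V$, whereas~\eqref{rho} gives
$E(Y1_{\{Y\leq r\}})\leq 2\rho\sqrt{Vr}=\kappa\rho V/2$. Therefore
$$P(K_\Lambda>r)\,\geq\,P(Y>r)\,\geq\,\kappa\rho/2\,\geq\,V^{-2}\,.$$
By~\eqref{tight}, $\mu\geq r/(18\ln V)$. Since $\mu\geq 2$, the integer $u=\min(\mu-1,V)$
satisfies $u\geq r/(36\ln V)$ and $P(K_\Lambda\geq u)>1/e$. On this last event, at least $u$
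sites of $\Lambda$ lie in a cluster of size at least $u$. Thus
$$u/e\,\leq\,|\Lambda|\,P(|C(0)|\geq u)\,\leq\,|\Lambda|\,\rho\sqrt{V/u}\,,$$
and the claim follows.
\end{proof}

\begin{proposition}\label{chain}
Let $k\geq 1$. There exist $\gamma$ and $V_0$, depending only on $d,p,k$, with the
following property. Suppose that $V\geq V_0$ and $\kappa=\kappa(n,m,V)\geq 1/V$. Let
$x,y\in\Lambda(kn)$, and let $H$ be the smallest rectangular box containing $x+\Lambda(2n)$
and $y+\Lambda(2n)$. Then
$$P\big(x+\Lambda(2n)\con y+\Lambda(2n)\text{ in }H+\Lambda(m)\big)\,\geq\,
\Big(\frac{\kappa}{\ln V}\Big)^\gamma\,.$$
\end{proposition}
\begin{proof}
Throughout, $V$ is large, and $c$ denotes positive constants depending on $d,p,k$.
Since $\kappa>0$, we have $n<V$. We may assume that $m\leq V$, because replacing $m$ by
$\min(m,V)$ does not change $\kappa$. We work in the graph $G=H+\Lambda(m)$, which has at
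most $V^{d+1}$ sites, with the target $T=y+\Lambda(2n)$. We set
$$\rho=\rho(V)\,,\quad\lambda=\ln V\,,\quad I=2dk\,,\quad
A=2(2d+4+4^{I+1})\,,\quad V'=\lceil AV\lambda\rceil\,,$$
$$\varepsilon=V^{2d+2-A/2}=V^{-2-4^{I+1}}\,,\qquad
\alpha_i=(\kappa/\lambda^8)^{4^i}\quad(0\leq i\leq I)\,.$$
Notice that $\alpha_i\geq V^{-2\cdot4^I}$.
\smallskip

\noindent
{\it Removing the clusters which are too large.}
We colour each site of $G$ green with probability $1/V$. Let $O$ be the union of the
clusters of $G$ which contain a green site. Given $O$, the configuration on
$G\setminus O$ has law $P^O$. Denoting by $C_G(o)$ the cluster of $o$ in $G$, we thus have,
for every non-empty $B\subset G$,
\begin{equation}\label{green}
E\big(P^O(C(o)=B)\big)\,=\,P(C_G(o)=B)\,(1-1/V)^{|B|}\,.
\end{equation}
We say that $O$ is good if $P^O(|C(o)|\geq V')\leq V^{-A/2}$ for all $o\in G$.
By~\eqref{green} and Markov's inequality, $O$ fails to be good with probability at most
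$|G|V^{-A/2}\leq\varepsilon/|G|$.

Suppose that $O$ is good. Let $o\in G$ and $U\subset G\setminus O$, and let $\chi,R$ be the
quantities of theorem~\ref{ineq} for the graph $G\setminus O$. We use~\eqref{rho} for the
sizes up to $V'$ and goodness for the larger ones. Since $\rho^2V'\geq 1$, we get
\begin{equation}\label{good}
R^2\leq\rho^2V'\,,\qquad\chi\leq 3\rho V'\,,\qquad
E^O(|C(o)\cap U|^2)\leq V'\chi+\varepsilon\,.
\end{equation}

\noindent
{\it The chain.}
For $o\in H$, we set
$$\Phi(o)\,=\,\sum_{l=1}^d\Big\lceil\frac{(|o_l-y_l|-2n)^+}{n}\Big\rceil\,.$$
This integer is at most $I$, and it vanishes exactly on $T$. We prove by induction on
$i\leq I$ that
\begin{equation}\label{ind}
\forall o\in H\qquad\Phi(o)\leq i\quad\Longrightarrow\quad
P\big(f_O(o)\geq\alpha_i\rho\big)\,\geq\,\alpha_i\,.
\end{equation}
If $o\in T$, then $f_O(o)=1$ as soon as $o$ is isolated and not green, so~\eqref{ind} holds
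for $i=0$. Suppose that it holds for some $i<I$. Since $\alpha_{i+1}\leq\alpha_i$, we need only
consider a site $o$ with $\Phi(o)=i+1$. Choose $l$ such that $|o_l-y_l|>2n$. Let $S$ be the
set of the sites $z\in\Lambda(2n)\setminus\Lambda(n)$ such that
$$|z_l|=\|z\|_\infty\,,\qquad z_j\,(y_j-o_j)\geq 0\quad\text{for }1\leq j\leq d\,.$$
For $z\in S$, we have $o+z\in H$ and $\Phi(o+z)\leq i$. By symmetry, $S$ carries a fraction at
least $1/(d2^d)$ of the sum defining $\kappa$. We set
$$U_O=\big\{\,z\in o+S:f_O(z)\geq\alpha_i\rho\,\big\}\,,\qquad
\chi_O=\sum_{z\in U_O}\tau_O(o,z)\,.$$
The set $O$ is an increasing function of independent variables, while $\tau_O$ and $f_O$
decrease with $O$. By the Harris inequality and the induction hypothesis,
$E(\chi_O)\geq\alpha_i\sum_{z\in o+S}E(\tau_O(o,z))$. We have $o+\Lambda(m)\subset G$ and
$(1-1/V)^V\geq 1/4$. Hence~\eqref{green} yields
$$E(\chi_O)\,\geq\,2w\,,\qquad\text{where}\quad w=\frac{\alpha_i\,\kappa\,\rho\,V}{d\,2^{d+3}}\geq 2\varepsilon\,.$$
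The sets $O$ which are not good contribute at most $\varepsilon$ to this expectation, and
$\chi_O\leq 3\rho V'$ for the others. Thus
$$P\big(O\text{ is good},\ \chi_O\geq w\big)\,\geq\,\frac{w}{6\rho V'}\,\geq\,
\frac{c\,\alpha_i\,\kappa}{\lambda}\,\geq\,\alpha_{i+1}\,.$$
On this event we apply theorem~\ref{ineq} in $G\setminus O$, with $U=U_O$ and
$\varphi=\alpha_i\rho$. In view of~\eqref{good}, we obtain
$$f_O(o)\,\geq\,c\,\min\Big(\frac{w}{V'},\ \frac{w\,\alpha_i^2}{\lambda^6V'}\Big)
\,\geq\,\frac{c\,\alpha_i^3\,\kappa\,\rho}{\lambda^7}\,\geq\,\alpha_{i+1}\,\rho\,.$$
This proves~\eqref{ind}.
\smallskip

\noindent
{\it From a site to a box.}
Let $\alpha=\alpha_I$, and let $X$ be the number of sites of $x+\Lambda(2n)$ which are
connected to $T$ in $G\setminus O$. By~\eqref{ind}, with probability at least $\alpha/2$, a
fraction at least $\alpha/2$ of the sites $o$ of $x+\Lambda(2n)$ satisfy $f_O(o)\geq\alpha\rho$.
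So, with probability at least $\alpha/4$, the set $O$ is good and
$$E^O(X)\,\geq\,\alpha^2\rho\,|\Lambda(2n)|/2\,\geq\,\varepsilon\,.$$
Two sites counted by $X$ either lie in the same cluster or are connected to $T$
disjointly. For such a set $O$, goodness and the BK inequality give
$$E^O(X^2)\,\leq\,V'E^O(X)+\varepsilon+E^O(X)^2\,\leq\,2V'E^O(X)+E^O(X)^2\,.$$
By the Cauchy--Schwarz inequality, $P^O(X>0)\geq\frac13\min(1,E^O(X)/V')$. Together with
lemma~\ref{dense}, this yields
$$P(X>0)\,\geq\,c\,\alpha^3\kappa^3\lambda^{-5/2}\,,$$
which is at least $(\kappa/\lambda)^\gamma$ for a suitable $\gamma$.
\end{proof}

\section{Completion of the proofs of theorems~\ref{main} and~\ref{tube}}
We take $p=p_c$ and we start with theorem~\ref{main}. If $\theta(p_c)$ were positive, the
Harris inequality and the uniqueness of the infinite cluster would give
$\tau(x,y)\geq\theta(p_c)^2$, and there would be nothing to prove. So we may assume that
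$\theta(p_c)=0$, without appealing to \cite{LE,OA}. Let
$$a_j\,=\,P\big(2^{j-1}<|C(0)|\leq 2^j\big)\,.$$
We claim that $a_j\geq\rho(2^j)/j^2$ for infinitely many $j$. Suppose not. Since $\rho$ is
non-increasing, we would have, for $j$ large,
$$P\big(|C(0)|>2^j\big)\,=\,\sum_{l>j}a_l\,\leq\,\rho(2^j)/j\,.$$
Set $r_j=2^{j/2}\rho(2^j)=\max_{v\leq 2^j}\sqrt v\,P(|C(0)|\geq v)$. For $j$ large and
$2^j<v\leq 2^{j+1}$, we would get
$$\sqrt v\,P(|C(0)|\geq v)\,\leq\,\sqrt2\,r_j/j\,.$$
Hence $r_j$ would be eventually constant, and $P(|C(0)|\geq v)$ would be $o(v^{-1/2})$.
The left hand side of~\eqref{ab} would then be $o(\sqrt h)$, a contradiction.

Let $j$ be a large index given by the claim, and let $V=2^j$. Let $n_0$ be the largest
power of two such that $|\Lambda(n_0)|\leq V/4$. If $V/2<|C(0)|\leq V$, then $C(0)$ is
contained in $\Lambda(V)$ and has at least $V/4$ sites outside $\Lambda(n_0)$. The set
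$\Lambda(V)\setminus\Lambda(n_0)$ is the union of at most $j$ annuli
$\Lambda(2n)\setminus\Lambda(n)$, with $n$ a power of two and $n_0\leq n<V$. For one of these
values of $n$,
$$\kappa(n,V,V)\,\geq\,\frac{1}{V\rho(V)}\cdot\frac{Va_j}{4j}\,\geq\,\frac{1}{4j^3}\,.$$
Let $\cN$ be the set of the integers $n$ obtained in this way. Since $n_0$ is of order
$V^{1/d}$, this set is infinite, and both $j$ and $\ln V$ are $O(\ln n)$. For a given $k$,
proposition~\ref{chain} gives the bound of theorem~\ref{main} for all but finitely many
$n\in\cN$. We enlarge $\gamma$ to cover the remaining values. This proves
theorem~\ref{main}.
\medskip

Suppose now that (S) holds. Let $V=n^{D+o(1)}$ be an integer which dominates the upper
bound on $|C(0)|$ in the second condition. Since $\delta\geq 2$, the first condition gives
$\rho(V)\leq V^{-1/\delta+o(1)}$. By the second condition,
$$\kappa(n,an,V)\,\geq\,\frac{n^{D-o(1)}\,n^{-D/\delta-o(1)}}{V^{1-1/\delta+o(1)}}\,=\,n^{-o(1)}\,.$$
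Fix an integer $\ell>4$. We apply proposition~\ref{chain} with $m=an$, $x=0$ and
$y=(\ell n,0,\dots,0)$. With probability $n^{-o(1)}$, there is an open path from $\Lambda(2n)$
to $y+\Lambda(2n)$ whose last $d-1$ coordinates stay in $[-(a+2)n,(a+2)n]$. Such a path
contains a crossing, in the first direction, of
$$[2n,(\ell-2)n]\times[-(a+2)n,(a+2)n]^{d-1}\,.$$
Given $k$ and a large integer $n'$, we take $n=\lfloor n'/(2a+4)\rfloor$ and
$\ell=4+2k(2a+4)$. The above box has length at least $kn'$ and width at most $n'$. By
translation invariance and monotonicity, $[0,kn']\times[0,n']^{d-1}$ is crossed in the
first direction with probability $(n')^{-o(1)}$. This proves theorem~\ref{tube}.

\end{document}
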